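\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{fullpage,amsmath,amssymb,amsthm,hyperref}

\newcommand{\ii}{\mathrm{i}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\dG}{\mathrm{d}\Gamma}
\newcommand{\hc}{\mathrm{h.c.}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cB}{\mathcal{B}}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title{Derivation of the skyrmion sigma model\\ from the dynamics of a quantum Hall ferromagnet}
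\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider electrons with spin in the lowest Landau level at integer filling, interacting through the Coulomb potential or another repulsive potential of fixed strength. We prove that, in the limit of many flux quanta, the many-body evolution of a slowly varying spin texture follows the Landau--Lifshitz equation. This holds for every skyrmion number and for as long as the solution is smooth. The spin stiffness is the one predicted by Sondhi, Karlhede, Kivelson and Rezayi, and the excess electron density follows the topological density of the texture. The convergence has an algebraic rate. No mean-field, weak-coupling or large-spin limit is taken.
\end{abstract}

\section{Introduction}

\subsection{General Introduction}

A strong magnetic field confines planar electrons to the lowest Landau level, where their kinetic energy is constant. When there is one electron per flux quantum, the repulsion aligns all the spins and the system is called a quantum Hall ferromagnet. Following Lee and Kane \cite{LK}, Sondhi, Karlhede, Kivelson and Rezayi \cite{SKKR} proposed that it is described at long wavelengths by a sigma model for the direction of the magnetization. The equation of motion of this model is, to leading order, the Landau--Lifshitz equation \cite{Moon,Stone}. Its stiffness is an explicit integral of the interaction. Moreover, the excess electron density should equal the topological density of the texture, so that skyrmions carry electric charge. Evidence for such skyrmions was found in \cite{Barrett}, and the model was extended to more internal states in \cite{AKL}.

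The known derivations use effective actions, Hartree--Fock states or gradient expansions \cite{SKKR,Moon,FBCM,Pasquier}. They are supported by exact results on a single spin wave \cite{BIE,KH} and on stationary skyrmions for a contact interaction \cite{MFB}. However, a texture of finite amplitude contains a number of spin waves proportional to the area, and the Hamiltonian has no small coupling. We know of no proof that the many-body evolution of such a texture obeys the sigma model. This paper gives one.

On the mathematical side, classical spin dynamics was derived for large spin or long-range exchange in \cite{FKL}, and Hartree--Fock dynamics was derived in mean-field regimes, for instance in \cite{BPS,PP}. Ground states of flat-band Hamiltonians closely related to ours are classified in \cite{SRML}. We use the counting method of Pickl and Knowles \cite{Pickl,KP}, adapted to fermions in \cite{PP}, and the particle--hole decomposition of \cite{BPS}. As in \cite{KP,LNS,BS}, the number of excitations is controlled together with their energy. The step that is specific to our problem is an estimate on the creation of pairs of spin waves. It plays the role of the one-block estimate in hydrodynamic limits \cite{GPV}.

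\subsection{The Quantum Hall Ferromagnet}

\subsubsection{The Lowest Landau Level}

We set the magnetic length to $1$ and work on a square torus with $M$ flux quanta. Its side is $L=\sqrt{2\pi M}$ and its lowest Landau level is isomorphic to $\C^M$. For $k\in\Z^2$ let $q_k=2\pi k/L$. The compression of $e^{\ii q_k\cdot x}$ to this level is $e^{-|q_k|^2/4}W_k$, where $W_k$ is a magnetic translation \cite{GMP,Haldane}. With a suitable choice of the orientation of the field and of the boundary phases,
\[
W_k=e^{-\ii\pi k_1k_2/M}U_1^{k_1}U_2^{k_2},\qquad U_1e_j=e^{2\pi\ii j/M}e_j,\quad U_2e_j=e_{j+1},\quad j\in\Z_M .
\]
Writing $q\wedge q'=q_1q_2'-q_2q_1'$, we have $W_k^*=W_{-k}$ and
\begin{equation}\label{eq:weyl}
W_kW_l=e^{\frac{\ii}{2}q_k\wedge q_l}W_{k+l},\qquad q_k\wedge q_l=\frac{2\pi}{M}\,k\wedge l .
\end{equation}
The electrons have $n\ge2$ internal states, so the one-body space is $\mathfrak h=\C^M\otimes\C^n$. The $W_k$ act on the first factor and $n\times n$ matrices on the second.

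\subsubsection{The Projected Interaction}

On $\bigwedge^N\mathfrak h$ we write $\dG(A)=\sum_{j=1}^NA_j$ and $\rho_k=\dG(W_k)$. Consider the periodic pair potential $L^{-2}\sum_{k\ne0}\widehat V(q_k)e^{\ii q_k\cdot x}$. Up to an additive constant, the interaction energy compressed to the lowest Landau level is
\begin{equation}\label{def:H}
H=\sum_{k\ne0}v_k\,\rho_k^*\rho_k,\qquad v_k=\frac{v(q_k)}{2L^2},\qquad v(q)=\widehat V(q)e^{-|q|^2/2}.
\end{equation}
The function $\widehat V$ does not depend on $M$. The predicted spin stiffness is
\begin{equation}\label{def:J}
J=\frac1{64\pi^3}\int_{\R^2}|q|^2v(q)\,\mathrm dq .
\end{equation}
For the Coulomb potential $1/|x|$ one has $\widehat V(q)=2\pi/|q|$ and $J=1/(16\sqrt{2\pi})$.

\subsubsection{Spin Textures}

Fix an integer filling $1\le\nu<n$. A texture is a smooth map $p$ from $\T^2=\R^2/\Z^2$ to the orthogonal projections of rank $\nu$ in $\C^n$. Its energy, topological density and skyrmion number are
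\[
\cE[p]=J\int_{\T^2}\tr(\nabla p\cdot\nabla p),\qquad
\omega[p]=\frac{\ii}{2\pi}\tr\big(p\,[\partial_1p,\partial_2p]\big),\qquad
\mathcal C=\int_{\T^2}\omega[p]\in\Z .
\]
To a matrix-valued function $f(x)=\sum_{m\in\Z^2}\hat f(m)e^{2\pi\ii m\cdot x}$ we associate the operator
\[
\Op(f)=\sum_m\hat f(m)W_m .
\]
For smooth $f$ it differs by $O(M^{-1})$ from the compression of $f(x/L)$. The microscopic state attached to $p$ is the Slater determinant of the spectral projection $P=\mathbf 1(\Op(p)>1/2)$. We will see that $P$ has rank $\nu M+\mathcal C$ for large $M$.

\subsection{The Dynamics}

\subsubsection{The Many-Body Dynamics}

A spin wave of wavelength $L$ has a frequency of order $L^{-2}$. We therefore measure time in units of $M$ and study
\begin{equation}\label{def:schro}
\ii\partial_t\Psi_t=MH\Psi_t,\qquad \|\Psi_0\|=1 .
\end{equation}
The one-body density matrix $\gamma_t$ is defined by $\tr(A\gamma_t)=\langle\Psi_t,\dG(A)\Psi_t\rangle$. It satisfies $0\le\gamma_t\le1$ and $\tr\gamma_t=N$.

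\subsubsection{The Landau--Lifshitz Equation}

\begin{definition}[\textbf{Landau--Lifshitz equation}]
A family of textures $p_t$ solves the Landau--Lifshitz equation if
\begin{equation}\label{eq:LL}
\ii\partial_tp=2J\,[p,\Delta p].
\end{equation}
\end{definition}

This is the Schr\"odinger map flow into a Grassmannian. Smooth data have a smooth solution on some time interval \cite{DW}.

\begin{remark}
For $n=2$ and $\nu=1$, write $p=\frac12(1+\mathbf S\cdot\boldsymbol\sigma)$ with $|\mathbf S|=1$ and $\boldsymbol\sigma$ the Pauli matrices. Then
\[
\partial_t\mathbf S=2J\,\mathbf S\times\Delta\mathbf S,\qquad \cE=\frac J2\int|\nabla\mathbf S|^2,\qquad \omega=-\frac1{4\pi}\,\mathbf S\cdot(\partial_1\mathbf S\times\partial_2\mathbf S).
\]
\end{remark}

\subsection{Main Theorem}

\begin{assumption}\label{ass}
The function $\widehat V$ is radial, positive and $C^1$ on $\R^2\setminus\{0\}$, and
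\[
\inf_{0<|q|\le1}\widehat V(q)>0,\qquad \widehat V(q)\le C(1+|q|^{-1}),\qquad |q|\,|\nabla\widehat V(q)|\le C\,\widehat V(q).
\]
\end{assumption}

The Coulomb, gate-screened Coulomb, Yukawa and contact interactions all satisfy this assumption.

\begin{theorem}[\textbf{From the many-electron dynamics to the sigma model}]\label{thm:main}
Suppose that Assumption~\ref{ass} holds. Let $p_t$ be a smooth solution of \eqref{eq:LL} on $[0,T]$ with skyrmion number $\mathcal C$, and let $N=\nu M+\mathcal C$. Let $\Psi_t\in\bigwedge^N\mathfrak h$ solve \eqref{def:schro}, with $\langle\Psi_0,H\Psi_0\rangle\le\cE[p_0]+1$. Define
\[
P_t=\mathbf 1(\Op(p_t)>1/2),\qquad \alpha(t)=\frac1M\tr\big((1-P_t)\gamma_t\big).
\]
There are constants $c,C>0$, independent of $M$ and $\Psi_0$, such that with
\[
\eta=\alpha(0)^{1/2}+\big(\langle\Psi_0,H\Psi_0\rangle-\cE[p_0]\big)_++M^{-c}
\]
the following statements hold for all large $M$ and all $t\in[0,T]$.
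\begin{enumerate}
\item[(i)] \emph{Spin dynamics.} We have
\begin{equation}\label{eq:main1}
\alpha(t)\le C\eta,\qquad \frac1M\tr\big|\gamma_t-\Op(p_t)\big|\le C\eta^{1/2}.
\end{equation}
\item[(ii)] \emph{Spin--charge relation.} For $m\in\Z^2\setminus\{0\}$ let
\[
r_m(t)=\langle\Psi_t,\rho_m\Psi_t\rangle-\int_{\T^2}e^{2\pi\ii m\cdot x}\,\omega[p_t](x)\,\mathrm dx .
\]
Then $|r_m(t)-r_m(0)|\le C_m\,\eta^{1/4}$.
\end{enumerate}
If $\Psi_0$ is the Slater determinant of $P_0$, then $\eta\le CM^{-c}$ and $|r_m(0)|\le C_m/M$.
\end{theorem}

\begin{remark}
The condition $\eta\to0$ involves only macroscopic quantities. It holds whenever the initial spin density converges weakly, that is, $M^{-1}\tr(\Op(f)\gamma_0)\to\int\tr(fp_0)$ for all smooth $f$, and the energy is at most $\cE[p_0]+o(1)$. To see this, take $f=1-p_0$ and use Lemma~\ref{lem:P}. In particular $\Psi_0$ need not be a Slater determinant.
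\end{remark}

\begin{remark}
In (ii) the density is not divided by $M$. The statement locates an excess charge of order one among $N$ electrons, and it does not follow from (i).
\end{remark}

\begin{remark}
A uniform Zeeman term commutes with $H$ and only adds a global spin rotation. The functional of \cite{SKKR} also contains the Coulomb energy of the charge $\omega$. For textures of size $L$ this energy is of order $L^{-1}$, and our estimates do not resolve it. We also do not treat Landau level mixing, fractional fillings, or times beyond a singularity of \eqref{eq:LL}.
\end{remark}

\subsection{Strategy of the Proof}

\subsubsection{Structure of the Paper}

We split each $\rho_k$ into blocks with respect to $P_t$. The diagonal blocks define a nonnegative excitation energy $D(t)$. The off-diagonal blocks create and annihilate spin waves, and they are small because $P_t$ varies slowly. We prove a Gr\"onwall inequality for a quantity comparable to $D+\alpha$.

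The difficult term creates two spin waves with opposite momenta of order one. The Cauchy--Schwarz inequality bounds it by $\alpha^{1/2}$, which is useless for Gr\"onwall's lemma. We improve this to $\alpha+M^{-c}$ in two steps. In a state of bounded energy, the commutation relations of the $\rho_k$ force the pair amplitude to be almost independent of the momentum, so it may be replaced by its average over a large ball. The antisymmetry of $\Psi$ turns this average into a sum over a small ball, where Cauchy--Schwarz is sufficient.

Section~\ref{sec:bounds} contains the operator bounds. Section~\ref{sec:HF} shows that $P_t$ almost solves the Hartree--Fock equation. Section~\ref{sec:count} estimates $\dot\alpha$ and treats the pair term. Section~\ref{sec:energy} controls the energy and the charge, and concludes the proof.

\subsubsection{Notation and Basic Identities}

Throughout, $M$ is large. The letter $C$ denotes constants that may depend on $n$, $\widehat V$, $T$ and $p$, and $a\lesssim b$ means $a\le Cb$. We write $\langle O\rangle=\langle\Psi,O\Psi\rangle$ and usually omit $t$. Sums containing $v_k$ run over $k\neq0$.

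As $k$ runs through representatives of $\Z_M^2$, the $M^{-1/2}W_k$ form an orthonormal basis of the operators on $\C^M$. Hence, for any operator $X$ on $\C^M$,
\begin{equation}\label{eq:complete}
\sum_{i\in\Z_M^2}W_iXW_i^*=M\tr X,\qquad \frac1M\sum_{j\in\Z_M^2}W_{-j}\otimes W_j=\mathbb F,
\end{equation}
where $\mathbb F$ exchanges the factors of $\C^M\otimes\C^M$. We also use $[\dG(A),\dG(B)]=\dG([A,B])$, and the bounds $\|a(f)\|=\|a^*(f)\|=\|f\|$ for the fermionic annihilation and creation operators. The latter imply $\|\dG(A)\|\le\tr|A|$. Finally, we set
\[
\cB(z)=\{k\in\Z^2:\ |q_k-z|\le1\},\qquad z\in\R^2 .
\]

\section{Operator Bounds}\label{sec:bounds}

\subsection{Sums over a Ball of Momenta}

\begin{lemma}[\textbf{Localized operators}]\label{lem:trace}
Let $\chi\in C^2(\R^2)$ be supported in $\{|q|\le2\}$ and let $z,y\in\R^2$. Then
\[
K=\frac1M\sum_k\chi(q_k-z)e^{\ii y\cdot q_k}W_k\qquad\text{satisfies}\qquad \tr|K|\lesssim\|\chi\|_{C^2},
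\]
uniformly in $z$ and $y$.
\end{lemma}

\begin{proof}
By \eqref{eq:weyl}, replacing $K$ by $W_iKW_j$ multiplies its coefficients by $e^{\ii(q_i-q_j)\wedge q_k/2}$ and by a constant phase, and translates them by $q_i+q_j$. We choose $i,j$ so as to cancel $z$ and $y$ up to $O(M^{-1/2})$ and absorb the remainders into $\chi$. We may thus assume that $z=y=0$ and that $\chi$ is supported in $\{|q|\le3\}$.

For $e=(1,0)$ or $(0,1)$, left multiplication by $\sqrt M(1-W_e)$ replaces $\chi$ by
\[
\sqrt M\big(\chi(q)-e^{\ii q_e\wedge q/2}\chi(q-q_e)\big).
\]
On functions supported in a fixed ball, this map is bounded from $C^{s+1}$ to $C^s$ uniformly in $M$. Let $T_a=1+\sqrt M(1-U_a)$ for $a=1,2$. The orthogonality of the $W_k$ gives $\|T_2T_1K\|_\HS\lesssim\|\chi\|_{C^2}$. Next,
\[
\tr|T_a|^{-2}\le\sum_{j\in\Z_M}\big(1+M|1-e^{2\pi\ii j/M}|^2\big)^{-1}\lesssim\sqrt M .
\]
Every eigenvector of $U_1$ has an overlap of modulus $M^{-1/2}$ with every eigenvector of $U_2$. Therefore $\|T_1^{-1}T_2^{-1}\|_\HS^2=M^{-1}\tr|T_1|^{-2}\tr|T_2|^{-2}\lesssim1$. The factorization $K=(T_1^{-1}T_2^{-1})(T_2T_1K)$ proves the claim.
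\end{proof}

\begin{lemma}[\textbf{Counting bound}]\label{lem:ball}
For all operators $A,B$ on $\mathfrak h$, all $z\in\R^2$ and all normalized $\Psi$,
\begin{align}
\frac1M\sum_{k\in\cB(z)}\|\dG(AW_kB)\Psi\|^2&\lesssim\|A\|^2\langle\dG(B^*B)\rangle,\label{eq:ball1}\\
\frac1M\sum_{k\in\cB(z)}\big\|\big(\dG(BW_kA)-\tr(BW_kA)\big)\Psi\big\|^2&\lesssim\|A\|^2\big(\tr BB^*-\langle\dG(BB^*)\rangle\big).\label{eq:ball2}
\end{align}
In particular, since $N\le nM$,
\begin{equation}\label{eq:ball3}
\sum_{k\in\cB(z)}\|\dG(AW_kB)\Psi\|^2\lesssim M^2\|A\|^2\|B\|^2 .
\end{equation}
\end{lemma}

\begin{proof}
Take $K$ as in Lemma~\ref{lem:trace}, with $y=0$ and $\chi=1$ on the unit ball. For $i\in\Z_M^2$ let
\[
K_i=W_iKW_i^*=\frac1M\sum_k\chi(q_k-z)e^{\ii q_i\wedge q_k}W_k .
\]
The indices $k$ that occur are distinct modulo $M$. By Parseval's identity on $\Z_M^2$, the left side of \eqref{eq:ball1} is at most $M^{-1}\sum_i\|\dG(AK_iB)\Psi\|^2$.

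Let $K_i=\sum_js_j|f_j\rangle\langle f'_j|$ be a singular value decomposition on $\mathfrak h$. Then
\[
\dG(AK_iB)=\sum_js_j\,a^*(Af_j)\,a(B^*f_j').
\]
We bound the creation operators in norm and use Cauchy--Schwarz to get
\[
\|\dG(AK_iB)\Psi\|^2\le\|A\|^2\,\tr|K|\;\langle\dG(B^*|K_i|B)\rangle .
\]
By \eqref{eq:complete} and Lemma~\ref{lem:trace}, $M^{-1}\sum_i|K_i|\lesssim1$. This proves \eqref{eq:ball1}. For \eqref{eq:ball2} we write
\[
\dG(BK_iA)-\tr(BK_iA)=-\sum_js_j\,a(A^*f_j')\,a^*(Bf_j),
\]
bound the annihilation operators in norm, and use $\|a^*(f)\Psi\|^2=\|f\|^2-\|a(f)\Psi\|^2$.
\end{proof}

\begin{lemma}[\textbf{Products}]\label{lem:prod}
Let $\theta_0$ be smooth and supported in $\{|q|,|q'|\le1\}$, and let
\[
\theta(q,q')=\theta_0(q-z,q'-z')\,e^{\ii(y\cdot q+y'\cdot q')}.
\]
For any vectors $\Phi_j\in\bigwedge^N\mathfrak h$, and uniformly in $z,z',y,y'$,
\[
\sum_l\Big\|\frac1M\sum_{k+j=l}\theta(q_k,q_j)\,\dG(AW_kB)\Phi_j\Big\|^2\lesssim\|\theta_0\|_{C^5}^2\|A\|^2\|B\|^2\sum_{j\in\cB(z')}\|\Phi_j\|^2 .
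\]
\end{lemma}

\begin{proof}
Expand $\theta_0$ in a Fourier series in $q'$ on a square of side $4$. The $C^2$ norms of the coefficients have a sum $\lesssim\|\theta_0\|_{C^5}$. Absorbing phases into the $\Phi_j$, we may thus replace $\theta$ by $\chi(q-z)e^{\ii y\cdot q}$, with $j$ restricted to $\cB(z')$. Let $\Xi_l$ be the vector inside the norm, and let $K_i=W_iKW_i^*$ with $K$ from Lemma~\ref{lem:trace}. Then
\[
\sum_le^{\ii q_i\wedge q_l}\,\Xi_l=\dG(AK_iB)\sum_{j\in\cB(z')}e^{\ii q_i\wedge q_j}\Phi_j,
\]
and $\|\dG(AK_iB)\|\lesssim\|\chi\|_{C^2}\|A\|\|B\|$. We conclude by applying Parseval's identity in $i\in\Z_M^2$ to both sides.
\end{proof}

\subsection{Density Fluctuations at Large Momenta}

The weight $v$ has Gaussian decay. Nevertheless, $H$ controls all density modes with only a polynomial loss.

\begin{lemma}[\textbf{Control of all density modes}]\label{lem:double}
For all $z\in\R^2$ and all normalized $\Psi$,
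\[
I(z):=\frac1M\sum_{k\in\cB(z)\setminus\{0\}}\|\rho_k\Psi\|^2\lesssim(1+|z|)^C\big(1+\langle H\rangle\big).
\]
\end{lemma}

\begin{proof}
For $|z|\le4$ we use that $v$ is bounded below on $\{0<|q|\le5\}$. For $|z|\ge M^{1/4}$ we use \eqref{eq:ball3}. It remains to show that $I(z)\lesssim I(z/2)$ for $4\le|z|\le M^{1/4}$, since the claim then follows by iteration.

Let $\chi\ge0$ be smooth, supported in the unit ball and equal to $1$ on $\{|q|\le3/4\}$. Set
\[
\theta(q,q')=\chi(q-z/2)\,\chi(q'-z/2)\,e^{-\ii q\wedge q'/2}.
\]
If $q=z/2+u$ and $q'=z/2+u'$, then $q\wedge q'=\frac12z\wedge(u'-u)+u\wedge u'$. Hence $\theta$ has the form required in Lemma~\ref{lem:prod}, with $\theta_0$ independent of $z$. By \eqref{eq:weyl},
\[
\frac1M\sum_{k+j=l}\theta(q_k,q_j)[\rho_k,\rho_j]=\lambda_l\rho_l,\qquad
\lambda_l=\frac1M\sum_{k+j=l}\chi(q_k-\tfrac z2)\,\chi(q_j-\tfrac z2)\big(1-e^{-\ii q_k\wedge q_l}\big).
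\]
For $l\in\cB(z)$ we have $3\le|q_l|\le2M^{1/4}$. Comparing the sum with an integral gives
\[
\operatorname{Re}\lambda_l\ge\frac1{2\pi}\int_{|u|\le1/4}\big(1-\cos(u\wedge q_l)\big)\,\mathrm du-CM^{-1/4}\ge\frac1C .
\]
We apply Lemma~\ref{lem:prod} to each of the two products in the commutator, with $\Phi_j=\rho_j\Psi$. Since $0\notin\cB(z/2)$, this gives $I(z)\lesssim I(z/2)$.
\end{proof}

\section{The Landau--Lifshitz Equation and Hartree--Fock Theory}\label{sec:HF}

\subsection{Quantization of a Texture}

By \eqref{eq:weyl}, $\Op(f)\Op(f')=\Op(f\star f')$, where
\[
(f\star f')(x)=\sum_{m,l}e^{\ii\pi m\wedge l/M}\hat f(m)\hat f'(l)\,e^{2\pi\ii(m+l)\cdot x}.
\]
The norms $|f|_s=\sum_m(1+|m|)^s\|\hat f(m)\|$ are submultiplicative for $\star$, and $\|\Op(f)\|\le|f|_0$. For a symbol depending on $M$ and $t$, we write $f=O(M^{-a})$ if, for each $s$ and $j$, we have $|\partial_t^jf|_s\le C_{s,j}M^{-a}$ on $[0,T]$ for large $M$. Only finitely many $s$ and $j$ will be used. For $f,f'=O(1)$,
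\begin{gather}
f\star f'=ff'-\frac{\ii}{4\pi M}(\partial_1f\,\partial_2f'-\partial_2f\,\partial_1f')+O(M^{-2}),\label{eq:moyal}\\
\tr\Op(f)=M\int_{\T^2}\tr f+O(M^{-1}),\label{eq:traceOp}\\
[\Op(f),W_k]=\sum_m\big(1-e^{\ii q_k\wedge q_m}\big)\hat f(m)W_mW_k,\qquad \|[\Op(f),W_k]\|\lesssim\frac{|q_k|}{\sqrt M}.\label{eq:comm}
\end{gather}
We set $Q=1-P$ and $c_k=\tr(PW_k)$.

\begin{lemma}[\textbf{The projection $P$}]\label{lem:P}
We have $P=\Op(p^M)$ with $p^M=p+O(M^{-1})$, and $\tr P=N$. For fixed $m\ne0$,
\begin{equation}\label{eq:cm}
c_m=\int_{\T^2}e^{2\pi\ii m\cdot x}\omega[p]+O(M^{-1}).
\end{equation}
Moreover, $\tilde c_k=|c_k|+|\dot c_k|$ satisfies
\begin{equation}\label{eq:ck}
\sum_k(1+|k|)^4\,v_k\,(\tilde c_k+\tilde c_k^2)\lesssim M^{-1/2}.
\end{equation}
\end{lemma}

\begin{proof}
We use the standard formula for deforming a projection \cite{Fedosov}. Let $A=\Op(p)$ and $Z=A^2-A$. By \eqref{eq:moyal}, $Z$ has the symbol $-\frac{\ii}{4\pi M}[\partial_1p,\partial_2p]+O(M^{-2})$. Since $(2A-1)^2=1+4Z$,
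\[
P=\tfrac12+(A-\tfrac12)(1+4Z)^{-1/2}.
\]
For large $M$ the binomial series converges at the level of symbols in $C^j([0,T];|\cdot|_s)$. Thus
\[
p^M=p+\frac{\ii}{4\pi M}(2p-1)[\partial_1p,\partial_2p]+O(M^{-2}),\qquad \tr p^M=\nu+\frac{\omega[p]}M+O(M^{-2}).
\]
By \eqref{eq:traceOp}, $\tr P=N+O(M^{-1})$. Both $\tr P$ and $N$ are integers, so they are equal.

The trace of $W_mW_k$ on $\C^M$ equals $M$ if $m=-k$, has modulus $M$ if $m+k\in M\Z^2$, and vanishes otherwise. This gives \eqref{eq:cm}. If $0<|k|\le M/2$, every $m$ with $m+k\in M\Z^2$ has $|m|\ge|k|$. The constant $\nu$ then does not contribute to $c_k$, and $\tilde c_k\le C_s|k|^{-s}$ for every $s$. Since $v_k\lesssim M^{-1/2}$, these $k$ satisfy \eqref{eq:ck}. For $|k|>M/2$ we use $\tilde c_k\lesssim M$ and $v_k\lesssim e^{-\pi|k|^2/M}$.
\end{proof}

\subsection{An Approximate Hartree--Fock Solution}

Up to a multiple of $P$ and of the identity, the Hartree--Fock operator is $h=h_{\rm x}+h_{\rm d}$, where
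\[
h_{\rm x}=2\sum_kv_k(P-W_k^*PW_k),\qquad h_{\rm d}=2\sum_kv_k\overline{c_k}\,W_k .
\]
We compare it with Kato's generator \cite{Kato},
\[
G=\ii[\dot P,P],\qquad\text{for which}\qquad \dot P=-\ii[G,P].
\]
It satisfies $PGP=QGQ=0$ and $G=\Op(g)$ with $g=O(1)$. Define
\begin{equation}\label{def:RE}
R=PhQ+QhP-\frac GM,\qquad E=\sum_kv_k\big(|c_k|^2+\tr(PW_kQW_k^*)\big).
\end{equation}

\begin{lemma}[\textbf{Consistency}]\label{lem:HF}
We have $\|R\|+\|\dot R\|\lesssim M^{-3/2}$ and $|E-\cE[p]|\lesssim M^{-1/2}$.
\end{lemma}

\begin{proof}
The symbol of $h_{\rm x}$ is obtained by multiplying the $m$-th Fourier coefficient of $p^M$ by
\[
\epsilon_m=2\sum_kv_k\big(1-\cos(q_k\wedge q_m)\big),
\]
which is the spin wave dispersion of \cite{BIE,KH}. Let $w$ be the product of $v$ with a monomial of degree two, extended by $w(0)=0$. By Assumption~\ref{ass}, $w$ is Lipschitz and
\begin{equation}\label{eq:w}
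|w(q)|+|\nabla w(q)|\lesssim e^{-|q|^2/4}.
\end{equation}
We expand the cosine and replace the Riemann sum by an integral. By \eqref{def:J},
\[
\big|M\epsilon_m-8\pi^2J|m|^2\big|\lesssim|m|^4M^{-1/2}.
\]
Hence $Mh_{\rm x}$ has the symbol $-2J\Delta p+O(M^{-1/2})$. By \eqref{eq:LL}, the symbol of $M[h_{\rm x},P]-\ii\dot P$ is $O(M^{-1/2})$. By \eqref{eq:comm} and \eqref{eq:ck}, the operator $[h_{\rm d},P]$ and its time derivative have norm $\lesssim M^{-3/2}$. The first claim now follows from
\[
R=\big[[h,P]-\ii\dot P/M,\;P\big].
\]
For the second, note that $E=\sum_kv_k|c_k|^2+\frac12\tr(Ph_{\rm x})$ and use \eqref{eq:ck} and \eqref{eq:traceOp}.
\end{proof}

\section{Number of Excited Electrons}\label{sec:count}

\subsection{Particle--Hole Decomposition}

Let $\cN=\dG(Q)$, so that $\alpha=\langle\cN\rangle/M\le n$. Since $\tr P=N$, we also have $\cN=\tr P-\dG(P)$. Consequently, if $Y$ commutes with $P$,
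\begin{equation}\label{eq:diag}
|\langle\dG(Y)\rangle-\tr PY|\le2\|Y\|M\alpha .
\end{equation}
We write
\begin{equation}\label{eq:split}
\rho_k=c_k+d_k+b_k+b_{-k}^*,\qquad d_k=\dG(PW_kP+QW_kQ)-c_k,\qquad b_k=\dG(PW_kQ).
\end{equation}
Then $d_k^*=d_{-k}$, $[\cN,d_k]=0$ and $[\cN,b_k]=-b_k$. Both $d_k$ and $b_k$ annihilate the Slater determinant $\Omega$ of $P$. The excitation energy is
\[
\cD=\sum_kv_k\,d_k^*d_k,\qquad D=\langle\cD\rangle\ge0 .
\]

\begin{lemma}[\textbf{Decomposition of the Hamiltonian}]\label{lem:dec}
We have $H-\dG(G)/M=E+\cD+\cR$, where
\begin{equation}\label{def:cR}
\begin{split}
\cR={}&2\sum_kv_k(d_k^*b_k+\hc)+2\sum_kv_kb_k^*b_k+\sum_kv_k(b_{-k}b_k+\hc)\\
&+2\sum_kv_k\overline{c_k}\,d_k+\big(\dG(Y)-\tr PY\big)+\dG(R)
\end{split}
\end{equation}
and $Y=\sum_kv_k[PW_kQ,QW_k^*P]$. The operator $Y$ commutes with $P$, and $\|Y\|\lesssim M^{-1}$.
\end{lemma}

\begin{proof}
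Insert \eqref{eq:split} into \eqref{def:H} and use $v_k=v_{-k}$. The terms containing some $c_k$ are
\[
\sum_kv_k|c_k|^2+2\sum_kv_k\overline{c_k}\,d_k+\dG(Ph_{\rm d}Q+Qh_{\rm d}P).
\]
In the remaining terms we move every $b$ to the right and every $b^*$ to the left. This gives $\cD$, the first line of \eqref{def:cR}, and the commutators
\[
\sum_kv_k[b_k,b_k^*]+\Big(\sum_kv_k[b_{-k},d_k]+\hc\Big).
\]
The first sum is $\dG(Y)$, and $\tr PY=\sum_kv_k\tr(PW_kQW_k^*)$. For the second,
\[
[b_{-k},d_k]=\dG(PW_k^*QW_kQ-PW_kPW_k^*Q)=-\dG\big(P(W_k^*PW_k+W_kPW_k^*)Q\big),
\]
so that $\sum_kv_k[b_{-k},d_k]=\dG(Ph_{\rm x}Q)$. The identity follows from \eqref{def:RE}. Finally, $PW_kQ=P[P,W_k]Q$, and \eqref{eq:comm} gives the bound on $Y$.
\end{proof}

In particular $\langle\Omega,H\Omega\rangle=E$.

\subsection{Control of $\alpha(t)$}

The energy is conserved, so $\langle H\rangle\le\cE[p_0]+1$ at all times. We use this bound from now on.

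\begin{theorem}[\textbf{Control of the excited electrons}]\label{thm:count}
There are constants $C_0>0$ and $0<c\le1/2$ such that, on $[0,T]$,
\[
|\langle\cR\rangle|+|\dot\alpha|\le\tfrac12D+C_0(\alpha+M^{-c}).
\]
\end{theorem}

We will also need to differentiate $\cR$, so we state the underlying estimates for a general symbol $f=O(1)$. With $X_k=[\Op(f),W_k]$, set
\[
b_k(f)=\dG(PX_kQ),\qquad d_k(f)=\dG(PX_kP+QX_kQ)-\tr PX_k .
\]
Note that $b_k=b_k(p^M)$.

\begin{proof}[Proof of Theorem~\ref{thm:count}]
We bound the expectations of the six terms in \eqref{def:cR}. By Lemma~\ref{lem:ann} below, the first two are $\lesssim(D\alpha)^{1/2}$ and $\lesssim\alpha$. By Lemma~\ref{lem:pair} below, the third is $\lesssim\alpha+M^{-c}$. By \eqref{eq:ck}, the fourth is $\lesssim D^{1/2}M^{-1/4}$. By \eqref{eq:diag}, the fifth is $\lesssim\alpha$. The last is at most $N\|R\|\lesssim M^{-1/2}$.

Since $\dot\cN=-\ii[\dG(G),\cN]$ and $[\cD,\cN]=0$, Lemma~\ref{lem:dec} gives $\dot\alpha=\ii\langle[\cR,\cN]\rangle$. This commutator consists of the summands of the first and third terms multiplied by constants, together with $\dG([R,Q])$. It therefore obeys the same bounds. We conclude with Young's inequality.
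\end{proof}

\subsection{The Terms that Annihilate $\Omega$}

\begin{lemma}\label{lem:ann}
For $f=O(1)$,
\begin{align*}
\sum_k(1+|q_k|)^4\,v_k\big(\|b_k(f)\Psi\|^2+\|d_k(f)\Psi\|^2\big)&\lesssim\alpha,\\
\sum_k(1+|q_k|)^4\,v_k\|b_k(f)^*\Psi\|^2&\lesssim1 .
\end{align*}
\end{lemma}

\begin{proof}
Expand $X_k$ as in \eqref{eq:comm}, use $|1-e^{\ii q_k\wedge q_m}|\lesssim|q_k||m|M^{-1/2}$, and apply Minkowski's inequality in $m$. Observe that $W_mW_k$ and $W_kW_m$ differ only by a phase, and that
\[
(1+|q_k|)^4|q_k|^2v_k\lesssim M^{-1}e^{-|q_k|^2/4}.
\]
It is therefore enough to bound
\[
M^{-2}\sum_ke^{-|q_k|^2/4}\|O_k\Psi\|^2,
\]
where $O_k$ is one of $\dG(AW_kQ)$, $\dG(PW_kA)-\tr(PW_kA)$ and $\dG(AW_kQ)^*$, and $\|A\|\le1$. Cover $\R^2$ by unit balls. In the first two cases, \eqref{eq:ball1} and \eqref{eq:ball2} give the bound $C\langle\cN\rangle/M$. In the third case, \eqref{eq:ball3} gives the bound $C$.
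\end{proof}

\subsection{The Pair Term}

\begin{lemma}[\textbf{Pairs of spin waves}]\label{lem:pair}
There is $c>0$ such that, for $f,f'=O(1)$,
\[
\Big|\sum_kv_k\langle b_{-k}(f)\,b_k(f')\rangle\Big|\lesssim\alpha+M^{-c}.
\]
\end{lemma}

\begin{proof}
\textbf{Reduction.} Expanding the exponential in \eqref{eq:comm} gives
\[
[\Op(f),W_k]=-L^{-1}\Op(q_k\wedge\nabla f)W_k+\sum_m\tau_{k,m}\hat f(m)W_mW_k,\qquad|\tau_{k,m}|\lesssim\frac{|q_k|^2|m|^2}{M}.
\]
Consider the norm $(\sum_kv_k\|\cdot\|^2)^{1/2}$. By \eqref{eq:ball3}, the first term contributes $O(1)$ to the vectors $b_k(f)\Psi$ and $b_k(f)^*\Psi$ in this norm, and the second contributes $O(M^{-1/2})$. Up to an error $O(M^{-1/2})$, we are left with four sums of the form $\sum_{k\in\Z^2}w(q_k)F(k)$. Here $w$ satisfies \eqref{eq:w},
\[
F(k)=M^{-2}\langle\beta_{-k}\beta'_k\rangle,\qquad \beta_k=\dG(PBW_kQ),\qquad\beta_k'=\dG(PB'W_kQ),
\]
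and $B,B'$ are operators with symbols $O(1)$. Let $M^{-1/4}\le\delta\le1$ be a parameter to be chosen.

\medskip
\textbf{A first bound.} For $X=PBW_kQ$ we have $[\beta_k,\beta_k^*]\le\dG(XX^*)\le CM$. By Cauchy--Schwarz,
\[
M^2|F(k)|\le\|\beta_{-k}\Psi\|^2+\|\beta'_k\Psi\|^2+CM .
\]
For a sequence $u$, let $\|u\|_*=\sum_{z\in\Z^2}\max_{k\in\cB(z)}|u_k|$. Then \eqref{eq:ball1} gives
\begin{equation}\label{eq:rough}
\sum_k|u_k||F(k)|\lesssim\|u\|_*\,\alpha+\frac1M\sum_k|u_k| .
\end{equation}
This bound uses only that $B$ and $B'$ are bounded.

\medskip
\textbf{The average over a large ball.} Fix a nonzero smooth $\chi\ge0$ supported in the unit ball. Let $\psi(q)=\lambda\delta^2\chi(\delta q)$, where $\lambda\lesssim1$ is chosen so that $M^{-1}\sum_k\psi(q_k)=1$. We claim that
\begin{equation}\label{eq:large}
\Big|\sum_k\psi(q_k)F(k)\Big|\lesssim\alpha+\delta^2 .
\end{equation}
We use the Fourier duality between direct and exchange terms in a Landau level; compare \cite{Haldane2}. Since $QP=0$, the product $\beta_{-k}\beta_k'$ has no one-body part. Hence
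\[
M^2F(k)=N(N-1)\big\langle(PB\otimes PB')(W_{-k}\otimes W_k)(Q\otimes Q)\big\rangle,
\]
where the operators act on the first two particles. The exchange of these particles is $\mathbb F\sum_{s,s'}e_{ss'}\otimes e_{s's}$, with $e_{ss'}$ the matrix units of $\C^n$. It acts as $-1$ on $(Q\otimes Q)\Psi$. By \eqref{eq:weyl} and \eqref{eq:complete},
\[
\sum_k\psi(q_k)(W_{-k}\otimes W_k)\,\mathbb F=\sum_{j\in\Z_M^2}\hat\psi_j\,W_{-j}\otimes W_j,\qquad \hat\psi_j=\frac1M\sum_k\psi(q_k)e^{\ii q_k\wedge q_j}.
\]
Therefore
\[
\sum_k\psi(q_k)F(k)=-\sum_{s,s'}\sum_{j\in\Z_M^2}\hat\psi_j\,F_{ss'}(j),
\]
where $F_{ss'}$ is defined like $F$, with $Be_{ss'}$ and $B'e_{s's}$ in place of $B$ and $B'$. Take representatives $j\in(-M/2,M/2]^2$. Summation by parts gives $|\hat\psi_j|\lesssim(1+|q_j|/\delta)^{-4}$. Thus $\|\hat\psi\|_*\lesssim1$ and $M^{-1}\sum_j|\hat\psi_j|\lesssim\delta^2$, and \eqref{eq:rough} proves \eqref{eq:large}.

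\medskip
\textbf{The amplitude is almost constant.} Let $S(q,q')=\sin(q\wedge q'/2)$. Let $\theta$ be smooth and supported in $\{|q|,|q'|\le\delta^{-1}\}$, with $\|\theta\|_{C^5}\lesssim\delta^{-C}$. We claim that
\begin{equation}\label{eq:flat}
\Big|\frac1M\sum_{k,j}(\theta S)(q_k,q_j)\big(F(k)-F(j)\big)\Big|\lesssim\delta^{-C}M^{-1/2}.
\end{equation}
We start from
\[
[W_l,PBW_kQ]=2\ii S(q_l,q_k)\,PBW_{k+l}Q+[W_l,PB]W_kQ+PBW_k[W_l,Q].
\]
With $l=k-j$ this gives
\begin{equation}\label{eq:ward}
[\rho_l,\beta_{-k}\beta'_j]=2\ii S(q_k,q_j)\big(\beta_{-k}\beta'_k-\beta_{-j}\beta'_j\big)+\Upsilon_{k,j}.
\end{equation}
Here $\Upsilon_{k,j}$ is a sum of four products, each containing one of $[W_l,PB]$, $[W_l,PB']$ and $[W_l,Q]$. By \eqref{eq:comm}, these commutators have norm $\lesssim\delta^{-1}M^{-1/2}$. For fixed $l$ we sum over $k$, using Cauchy--Schwarz and \eqref{eq:ball3}. There are $O(\delta^{-2}M)$ values of $l$, so
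\[
\sum_{k,j}|\theta(q_k,q_j)|\,|\langle\Upsilon_{k,j}\rangle|\lesssim\delta^{-C}M^{5/2}.
\]
Next let
\[
O_l=\frac1M\sum_{k-j=l}\theta(q_k,q_j)\,\beta_{-k}\beta'_j .
\]
A partition of unity splits $\theta$ into $O(\delta^{-4})$ pieces, each supported in a product of unit balls. Lemma~\ref{lem:prod} and \eqref{eq:ball3}, applied to $O_l$ and to $O_l^*$, give
\[
\sum_l\big(\|O_l\Psi\|^2+\|O_l^*\Psi\|^2\big)\lesssim\delta^{-C}M^2 .
\]
Since the energy is bounded, Lemma~\ref{lem:double} gives
\[
\sum_{0<|q_l|\le2/\delta}\|\rho_l\Psi\|^2\lesssim\delta^{-C}M .
\]
We have $[\rho_0,O_0]=0$ and $\langle[\rho_l,O_l]\rangle=\langle\rho_{-l}\Psi,O_l\Psi\rangle-\langle O_l^*\Psi,\rho_l\Psi\rangle$. Hence
\[
M\sum_l|\langle[\rho_l,O_l]\rangle|\lesssim\delta^{-C}M^{5/2}.
\]
We now take the expectation of \eqref{eq:ward}, multiply by $M^{-3}\theta(q_k,q_j)$ and sum. This proves \eqref{eq:flat}.

\medskip
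\textbf{End of the proof.} Mollifying $w$ at scale $\delta$ and cutting it off, we obtain a smooth $w_\delta$ supported in $\{|q|\le\delta^{-1}\}$, with $|w-w_\delta|\lesssim\delta e^{-|q|}$ and $\|w_\delta\|_{C^5}\lesssim\delta^{-5}$. By \eqref{eq:rough}, replacing $w$ by $w_\delta$ costs $O(\delta)$. We apply \eqref{eq:flat} with
\[
\theta(q,q')=w_\delta(q)\,\psi(q')\,\frac{S}{S^2+\delta^2}.
\]
Then $\theta S=w_\delta(q)\psi(q')(1-\kappa)$, where $\kappa=\delta^2/(S^2+\delta^2)$. We obtain
\begin{equation}\label{eq:last}
\begin{split}
\sum_kw_\delta(q_k)F(k)={}&\Big(\frac1M\sum_kw_\delta(q_k)\Big)\sum_j\psi(q_j)F(j)\\
&+\sum_k(u_k-u_k')F(k)+O(\delta^{-C}M^{-1/2}),
\end{split}
\end{equation}
with
\[
u_k=\frac{w_\delta(q_k)}M\sum_j\psi(q_j)\kappa(q_k,q_j),\qquad u_j'=\frac{\psi(q_j)}M\sum_kw_\delta(q_k)\kappa(q_k,q_j).
\]
Since $0\le\kappa\le1$, we have $\|u\|_*+\|u'\|_*\lesssim1$.

For fixed $q\ne0$, the function $\kappa(q,\cdot)$ is periodic in the direction orthogonal to $q$, with period $2\pi/|q|$. Its integral over one period is $\lesssim\delta/|q|$. Hence
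\[
\int\psi(q')\kappa(q,q')\,\mathrm dq'\lesssim\delta\,(1+\delta/|q|).
\]
We integrate this against $|w_\delta(q)|$ and compare the sums with integrals. This gives
\[
\frac1M\sum_k\big(|u_k|+|u_k'|\big)\lesssim\delta+\delta^{-C}M^{-1/2}.
\]
By \eqref{eq:rough} and \eqref{eq:large}, the right side of \eqref{eq:last} is therefore $O(\alpha+\delta+\delta^{-C}M^{-1/2})$, with constants independent of $\delta$. We choose $\delta=M^{-c}$ with $c>0$ small.
\end{proof}

\section{Evolution of the Energy and of the Charge}\label{sec:energy}

\subsection{Bound on the Excitation Energy}

\begin{theorem}[\textbf{Control of the excitation energy}]\label{thm:energy}
On $[0,T]$ we have $D+\alpha\lesssim\eta$.
\end{theorem}

\begin{proof}
For one-body operators let $\nabla_tX=\dot X+\ii[G,X]$, and for many-body operators let $\nabla_tO=\dot O+\ii[\dG(G),O]$. These maps are derivations. They commute with $\dG$ and with taking adjoints, and $\partial_t\tr X=\tr\nabla_tX$. By \eqref{def:schro} and Lemma~\ref{lem:dec},
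\[
\frac{\mathrm d}{\mathrm dt}\langle O\rangle=\langle\nabla_tO\rangle+\ii M\langle[\cD+\cR,O]\rangle .
\]
For $O=\cD+\cR$ the commutator vanishes. Since $\nabla_tP=0$ and $\nabla_tW_k=\ii[\Op(g),W_k]$, we have
\[
\nabla_td_k=\ii\,d_k(g),\qquad\nabla_tb_k=\ii\,b_k(g).
\]
Lemma~\ref{lem:ann} then gives $|\langle\nabla_t\cD\rangle|\lesssim(D\alpha)^{1/2}$. The operator $\nabla_tY$ commutes with $P$ and has norm $\lesssim M^{-1}$, by \eqref{eq:comm}. Also $\|\nabla_tR\|\lesssim M^{-3/2}$, by Lemma~\ref{lem:HF}.

We apply the product rule to \eqref{def:cR}. The resulting terms are bounded as in the proof of Theorem~\ref{thm:count}, using Lemmas~\ref{lem:ann} and~\ref{lem:pair} with $f,f'\in\{p^M,g\}$, and using \eqref{eq:ck} for $\dot c_k$. We obtain
\begin{equation}\label{eq:dE}
\Big|\frac{\mathrm d}{\mathrm dt}\langle\cD+\cR\rangle\Big|\lesssim D+\alpha+M^{-c}.
\end{equation}
Define
\[
\Lambda=\langle\cD+\cR\rangle+(C_0+1)(\alpha+M^{-c}).
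\]
By Theorem~\ref{thm:count}, $\Lambda\ge\frac12D+\alpha+M^{-c}$. The same theorem and \eqref{eq:dE} give $\dot\Lambda\lesssim\Lambda$, so $\Lambda(t)\lesssim\Lambda(0)$ by Gr\"onwall's lemma.

It remains to bound $\Lambda(0)$. We have $\langle\cD+\cR\rangle=\langle H\rangle-E-M^{-1}\tr(G\gamma)$. Since $G$ is off-diagonal and $0\le\gamma\le1$,
\[
|\tr(G\gamma)|\le2\|G\|_\HS\|Q\gamma\|_\HS\lesssim M\alpha^{1/2}.
\]
Together with Lemma~\ref{lem:HF}, this shows that $\Lambda(0)\lesssim\eta$.
\end{proof}

\subsection{The Charge Density}

The energy does not control a single mode $\rho_m$ with an error $o(1)$. We use the equation of motion of that mode instead.

\begin{proposition}\label{prop:charge}
For fixed $m\ne0$ and $t\in[0,T]$,
\[
\Big|\frac{\mathrm d}{\mathrm dt}\big(\langle\rho_m\rangle-c_m\big)\Big|\le C_m\,\eta^{1/4}.
\]
\end{proposition}

\begin{proof}
In this proof, constants may depend on $m$. By \eqref{eq:weyl} and a shift of the summation index,
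\[
\ii M[H,\rho_m]=\sum_{k\ne0,-m}\sigma_k\,\rho_k^*\rho_{k+m},\qquad\sigma_k=2M(v_{k+m}-v_k)\sin\frac{\pi\,k\wedge m}M .
\]
The terms with $|k|>M$ are exponentially small in $M$, and we discard them. For the others, Assumption~\ref{ass} gives
\[
|\log v_{k+m}-\log v_k|\lesssim|k|^{-1}+|k|/M\lesssim1 .
\]
With $\tilde v_k=(1+|q_k|)^2v_k$, it follows that $|\sigma_k|\lesssim\min(\tilde v_k,\tilde v_{k+m})$.

Write $\rho_k\Psi=b_{-k}^*\Psi+\xi_k$, where $\xi_k=(c_k+d_k+b_k)\Psi$. Solving \eqref{eq:split} for $d_k$ and using \eqref{eq:ck} and Lemmas~\ref{lem:double} and~\ref{lem:ann}, we find
\[
\sum_k(1+|q_k|)^4v_k\|d_k\Psi\|^2\lesssim1 .
\]
By Cauchy--Schwarz, $\sum_k\tilde v_k\|d_k\Psi\|^2\lesssim D^{1/2}$. Theorem~\ref{thm:energy}, Lemma~\ref{lem:ann} and \eqref{eq:ck} now give
\[
\sum_k\tilde v_k\|\xi_k\|^2\lesssim\eta^{1/2},\qquad\sum_k\tilde v_k\|b_{-k}^*\Psi\|^2\lesssim1 .
\]
Moreover,
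\[
b_{-k}b^*_{-k-m}=b^*_{-k-m}b_{-k}+\dG(Z_k),\qquad Z_k=[PW_{-k}Q,QW_{k+m}P].
\]
The operator $Z_k$ commutes with $P$, and $\|Z_k\|\lesssim(1+|q_k|)^2/M$. Using Lemma~\ref{lem:ann} and \eqref{eq:diag}, we conclude that
\[
\ii M\langle\Psi,[H,\rho_m]\Psi\rangle=\sum_k\sigma_k\tr(PZ_k)+O(\eta^{1/4}).
\]
The same formula holds with $\Omega$ in place of $\Psi$, because then $\xi_k=c_k\Omega$. It is therefore enough to compute the expectation in $\Omega$.

We have $\rho_m\Omega=c_m\Omega+\dG(QW_mP)\Omega$. By Lemma~\ref{lem:dec}, the component of $H\Omega$ with $\cN=1$ is $\dG(Q(G/M+R)P)\Omega$. Hence
\[
\ii M\langle\Omega,[H,\rho_m]\Omega\rangle=\ii\tr\big(W_m[P,G+MR]\big)=\dot c_m+\ii M\tr\big(R\,[W_m,P]\big).
\]
By \eqref{eq:comm}, $\|[W_m,P]\|\lesssim M^{-1}$. Since $\dim\mathfrak h=nM$ and $\|R\|\lesssim M^{-3/2}$, the last term is $O(M^{-1/2})$.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
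The bound on $\alpha$ is contained in Theorem~\ref{thm:energy}. Since $0\le\gamma\le1$ and $\tr\gamma=\tr P$,
\[
\|\gamma-P\|_\HS^2\le2\big(N-\tr P\gamma\big)=2M\alpha .
\]
Thus $\tr|\gamma-P|\le(nM)^{1/2}\|\gamma-P\|_\HS\lesssim M\eta^{1/2}$. By Lemma~\ref{lem:P}, $\tr|P-\Op(p)|\lesssim1$, and \eqref{eq:main1} follows.

Statement (ii) follows by integrating Proposition~\ref{prop:charge} in time and using \eqref{eq:cm}.

Finally, if $\Psi_0$ is the Slater determinant of $P_0$, then $\alpha(0)=0$, $\langle\Psi_0,H\Psi_0\rangle=E(0)$ and $\langle\Psi_0,\rho_m\Psi_0\rangle=c_m(0)$. Lemma~\ref{lem:HF} and \eqref{eq:cm} give the last assertion.
\end{proof}

\end{document}
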